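\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{An interval of Tur\'an densities begins at $r!/r^r$\\ for every $r\ge4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The least positive Tur\'an density of $r$-uniform graphs is $r!/r^r$, and Erd\H os conjectured that it is followed by a gap. We prove that it is followed by a whole interval of Tur\'an densities whenever $r\ge4$. More precisely, there is an absolute constant $\kappa>0$ such that for every $r\ge4$ and every
\[
\theta\in\Big[\frac{r!}{r^r},\,(1+\kappa)\frac{r!}{r^r}\Big]
\]
some monotone property $\mathcal P$ of $r$-graphs satisfies $\pi(\mathcal P)=\lambda^{(\alpha)}(\mathcal P)=\theta$ for all $\alpha\ge1$. Previously, the conjecture was known to fail for $r\ge5$, and such an interval was known for $r\ge18$. The case $r=3$ remains open.
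\end{abstract}

\section{Introduction and main results}

Nikiforov \cite{Nik} proved that the maximum number of edges and the maximum largest eigenvalue in a hereditary property of $r$-graphs are governed asymptotically by one and the same constant. This paper is about the following question:\medskip

\emph{Which numbers can this constant be?}\medskip

By a theorem of Erd\H os \cite{Erd64}, it is either $0$ or at least $r!/r^r$, the density of the complete $r$-partite $r$-graphs. For every $r\ge4$ we shall show that all numbers immediately above this threshold occur.

\subsection{Background}

A number $\theta\in[0,1)$ is a \textbf{jump} for $r$ if there is $c>0$ with the following property: for all $\theta'>\theta$ and $m\ge r$, every sufficiently large $r$-graph of edge density at least $\theta'$ has a subgraph of order $m$ and edge density at least $\theta+c$. For $r=2$ every number is a jump, and for every $r$ the numbers below $r!/r^r$ are jumps. Erd\H os conjectured that all numbers are jumps, and Frankl and R\"odl \cite{FrRo} disproved this for $r\ge3$. He offered a separate prize of \$500 for deciding the first undecided value, $r!/r^r$.

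Frankl, Peng, R\"odl and Talbot \cite{FPRT} found the non-jump $\frac52\,r!/r^r$. After several improvements, Liu and Mubayi \cite{LiMu} showed that $4/9$ is a non-jump for $3$-graphs, which gives $2\,r!/r^r$ by a lifting theorem of Peng \cite{Peng}. Liu and Pikhurko \cite{LiPi} found the first intervals of Tur\'an densities, including one ending at $1$. On the other hand, Baber and Talbot \cite{BaTa} proved that every number in $[0.2299,0.2316)$ is a jump for $r=3$.

Two recent results reach $r!/r^r$ itself. Gu \cite{Gu} proved that it is a non-jump for $r\ge5$; Gillott and Randall Shaw \cite{GiSh} derived further non-jumps from this. Li, Liu and Mubayi proved that every number in $[r!/r^r,1]$ is a Tur\'an density when $r$ is large, and a version of their theorem holds for $r\ge18$. We quote these results from the accounts in \cite{GiSh} and \cite{LiLi}, and we use neither of them.

\subsection{Overview}

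We obtain an interval beginning at $r!/r^r$ for every $r\ge4$. For $r=4$, the papers above do not decide even whether its left endpoint is a jump.

We construct $4$-graphs whose polynomial equals $1$, minus a weighted sum of squares, plus one small gain term. If a weighting does better than a single edge, then all the squares are small, and this determines the weights one after another. The forced weights make the gain tiny. They also provide edges of geometrically decreasing weight, and by deleting suitable sets of these edges we use up the gain in arbitrarily fine steps.

The general plan of controlling the optimal weights by auxiliary edges is also that of Li, Liu and Mubayi, as described in \cite{LiLi}. Tuning a maximum along a geometrically decaying tail goes back to Shearer's work on limit points of eigenvalues \cite{She}. The difficulty here is to do both with edges of only four vertices.

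\subsection{The basics}

For an $r$-graph $G$ put $f_G(\mathbf x)=\sum_{e\in E(G)}\prod_{i\in e}x_i$. As in \cite{Nik}, for $\alpha\ge1$ let
\[
\lambda^{(\alpha)}(G)=\max_{\|\mathbf x\|_\alpha=1}r!\,f_G(\mathbf x).
\]
A \textbf{weighting} of $G$ is a nonnegative vector whose entries sum to $r$. Write $\Lambda(G)$ for the maximum of $f_G$ over all weightings, so that the Lagrangian of $G$ is
\[
\lambda^{(1)}(G)=\Lambda(G)\,r!/r^r .
\]
If $G$ has an edge, then $\Lambda(G)\ge1$.

For a hereditary property $\mathcal P$, let $\pi(\mathcal P)$ be the limit of the maximum edge density of its members of order $n$. Let $\lambda^{(\alpha)}(\mathcal P)$ be the limit of the maximum of $n^{r/\alpha-r}\lambda^{(\alpha)}(G)$ over these members. Nikiforov \cite{Nik} proved that the latter limit exists, that $\lambda^{(1)}(\mathcal P)\ge\pi(\mathcal P)$, and that $\lambda^{(\alpha)}(\mathcal P)=\pi(\mathcal P)$ for $\alpha>1$. He calls $\mathcal P$ \textbf{flat} if equality holds also for $\alpha=1$. A \textbf{Tur\'an density} is a number $\pi(\mathcal P)$, where $\mathcal P$ is monotone, that is, defined by a possibly infinite family of forbidden subgraphs.

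\subsection{Densities just above $r!/r^r$}

Here is our main result.

\begin{theorem}\label{main}
There is an absolute constant $\kappa>0$ such that for every $r\ge4$ and every $\theta\in[r!/r^r,(1+\kappa)r!/r^r]$ there is a monotone flat property $\mathcal P$ of $r$-graphs with
\[
\pi(\mathcal P)=\lambda^{(\alpha)}(\mathcal P)=\theta\qquad\text{for all }\alpha\ge1 .
\]
\end{theorem}

\begin{corollary}\label{jump}
If $r\ge4$, then no number in $[r!/r^r,(1+\kappa)r!/r^r)$ is a jump for $r$.
\end{corollary}

Both statements follow from a theorem about finite $4$-graphs.

\begin{theorem}\label{four}
There is $\kappa>0$ such that for every $\gamma\in[1,1+\kappa]$ and every integer $N\ge1$ there is a $4$-graph $G$ with
\[
\gamma-0.4^N<\Lambda(G)\le\gamma .
\]
\end{theorem}

Gillott and Randall Shaw \cite{GiSh} proved that if $H$ is a $k$-graph with at least one edge, then $\Lambda(H)r!/r^r$ is a non-jump for all $r\ge k+5$. We obtain an interval in place of a point, one uniformity earlier.

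\begin{corollary}\label{prod}
If $H$ is a $k$-graph with at least one edge and $r\ge k+4$, then the conclusion of Theorem \ref{main} holds for every $\theta\in[\Lambda(H)r!/r^r,\,(1+\kappa)\Lambda(H)r!/r^r]$.
\end{corollary}

The $4$-graphs are defined in Section \ref{con}. Section \ref{lem} contains two lemmas about their weightings, and Section \ref{pf} contains the proofs of the statements above. We finish with open problems in Section \ref{rem}.

\section{\label{con}Some $4$-graphs and their polynomials}

Once a weighting is fixed, \emph{we use the same symbol for a vertex, or a set of vertices, and for its total weight}. The weight of an edge is the product of the weights of its vertices, and $f_G$ denotes the value of the polynomial at the given weighting.

\subsection{An identity}

Let $U^+,V^+,X,\{z\}$ be disjoint finite sets. Suppose that for every $x\in X$ we are given a set $S(x)\subset U^+\cup V^+$, and for all $u\in U^+$, $v\in V^+$ a set $F(u,v)\subset X$, such that
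\begin{equation}\label{comp}
\text{if }x\in F(u,v),\text{ then }S(x)\text{ contains both or neither of }u,v.
\end{equation}
Let $G_0$ be the $4$-graph with the following edges, where $u\in U^+$, $v\in V^+$ and $x,x'\in X$:
\begin{itemize}
\item[(a)] $\{u,v,x,z\}$, if $x\notin F(u,v)$ and $S(x)$ contains both or neither of $u,v$;
\item[(b)] $\{u,v,x,x'\}$, if $x\in F(u,v)$ and $x'\notin F(u,v)$;
\item[(c)] $\{g,g',x,z\}$, if $g,g'$ are both in $U^+$ or both in $V^+$, $g\in S(x)$ and $g'\notin S(x)$.
\end{itemize}
Given a weighting, define $a,b,\eta,\delta$ by
\[
U^+=a+\eta,\qquad V^+=a-\eta,\qquad X=b+\delta,\qquad z=b-\delta,
\]
so that $a+b=2$. For $x\in X$ put
\[
\ell(x)=\eta-\big(S(x)\cap U^+\big)+\big(S(x)\cap V^+\big).
\]

\begin{proposition}\label{iden}
For every weighting,
\[
f_{G_0}=a^2b^2-\delta^2\eta^2-\sum_{u\in U^+,\,v\in V^+}uv\,\big(F(u,v)-\delta\big)^2-z\sum_{x\in X}x\,\ell(x)^2 .
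\]
\end{proposition}

\begin{proof}
Join each pair $u,v$ to all edges of the complete bipartite graph with parts $X\setminus F(u,v)$ and $F(u,v)\cup\{z\}$. The resulting $4$-sets have total weight $uv\,(b^2-(F(u,v)-\delta)^2)$. Join each pair $x,z$ to all edges of the complete bipartite graph on $U^+\cup V^+$ with one part $U^+\triangle S(x)$. This part weighs $a+\ell(x)$, so the resulting $4$-sets have total weight $xz\,(a^2-\ell(x)^2)$.

Every edge of type (b) or (c) has been produced once. By (\ref{comp}), every set $\{u,v,x,z\}$ has been produced at least once, and it has been produced twice exactly when it is an edge. Nothing else has been produced. Hence $f_{G_0}$ is the sum of the weights above minus $U^+V^+Xz$. It remains to note that
\[
(a^2-\eta^2)b^2+(b^2-\delta^2)a^2-(a^2-\eta^2)(b^2-\delta^2)=a^2b^2-\delta^2\eta^2. \qedhere
\]
\end{proof}

\subsection{The construction}

Fix integers $n\ge14$ and $N\ge1$. Let $U^+=U\cup\{w\}$ and $V^+=V\cup\{w'\}$. The sets $U$, $V$ and $X$ are partitioned into the following \textbf{cells}:
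\begin{gather*}
U:\ u_1,\dots,u_{n+1};\qquad\qquad V:\ v_1,\dots,v_{n+1};\\
X:\ c_0,c_0',\dots,c_{n+1},c_{n+1}',\quad p_0,\dots,p_n,\quad q_3,\dots,q_n,\quad Y.
\end{gather*}
Write $U_j=\bigcup_{i>j}u_i$, $V_j=\bigcup_{i>j}v_i$ and $R_j=q_3\cup\dots\cup q_j$. Every cell is a single vertex, with seven exceptions. Two of them are
\[
u_3=\{t_1,\dots,t_{N+1}\},\qquad Y=\{y_1,y_1',\dots,y_N,y_N',y_{N+1}\}.
\]
Let $T_k$ and $Y_k$ consist of the vertices of $u_3$ and $Y$, respectively, whose index exceeds $k$. Thus $T_0=u_3$ and $Y_0=Y$. Put also $t_0=u_4$.

The other five exceptions are $u_1,v_1,p_0,p_1,p_2$. Each of these cells has one vertex for every set $I\subset\{0,1,\dots,N\}$. Let $O_k$ consist of the vertices of $p_0\cup p_1\cup p_2$ with $k\in I$, and let $O_k'$ consist of the vertices of $u_1\cup v_1$ with $k\in I$. Using product distributions, we see that
\begin{equation}\label{free}
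\parbox{0.85\textwidth}{the weight of each of these five cells can be distributed so that, for all $k$ simultaneously, any prescribed fraction of it lies on the vertices with $k\in I$.}
\end{equation}

Define
\begin{align*}
S(c_{j-1})&=u_j\cup V_j, & S(c_{j-1}')&=U_j\cup V_j &&(1\le j\le n),\\
S(y_k)&=t_k\cup O_k', & S(y_k')&=T_k\cup O_k' &&(1\le k\le N),
\end{align*}
let $S(y_{N+1})=O_0'$, and let $S(x)=\varnothing$ for all other $x$. Below, $F(A,B)=C$ means that $F(u,v)=C$ for all $u\in A$ and $v\in B$. Define $F(w,w')=\varnothing$ and
\begin{gather*}
F(w,v_j)=c_j,\qquad F(u_j,w')=c_j'\qquad(1\le j\le n+1),\\
F(u_1,v_1)=c_0'\cup p_1,\qquad F(u_1,V_1)=c_0\cup p_0\cup p_2,\\
F(U_1,v_1)=p_0\cup p_1,\qquad F(u_2,v_2)=Y,\\
F(u_j,v_2)=p_{j-1}\cup q_j,\qquad F(u_2,v_j)=p_j\cup R_j\qquad(3\le j\le n).
\end{gather*}
For $1\le k\le N$ define
\[
F(t_{k-1},v_3)=Y_k\cup O_k,\quad F(t_{k-1},v_4)=y_k'\cup O_k,\quad F(t_{k-1},V_4)=y_k\cup O_k .
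\]
For all other pairs let $F(u,v)=O_0$.

Let us check (\ref{comp}). For $j\ge1$, the sets $S(c_j)$ and $S(c_j')$ lie in $U_j\cup V_j$, so they miss $w,w',u_j,v_j$. The set $S(c_0')$ misses $u_1\cup v_1$, while $S(c_0)$ contains $u_1\cup V_1$. If $y\in Y$, then $S(y)\subset u_1\cup v_1\cup u_3$, so $S(y)$ misses $u_2$ and $V_1$. If, moreover, $y\in F(t_{k-1},v)$ for some $v$, then $y$ has index at least $k$, and $t_{k-1}\notin S(y)$. This covers all $x$ with $S(x)\ne\varnothing$.

Let $G=G_{n,N}$ be obtained from $G_0$ by deleting the edges $\{w,w',x,z\}$ for all $x\in X$, and adding the edges
\[
\{w,w',u,v\}\quad(u\in U,\ v\in V)\qquad\text{and}\qquad\{w,w',c_0,c_0'\}.
\]
Given a weighting, write $a=1+\xi$, $b=1-\xi$, and put
\begin{gather*}
\phi=1-a^2b^2=2\xi^2-\xi^4,\qquad\sigma=c_0+c_0',\qquad\varepsilon=c_0c_0'\le\sigma^2/4,\\
Q=\sum_{(u,v)\ne(w,w')}uv\,\big(F(u,v)-\delta\big)^2+z\sum_{x\in X}x\,\ell(x)^2 .
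\end{gather*}
The deleted edges weigh $ww'(b^2-\delta^2)$ in total, so Proposition \ref{iden} gives
\begin{equation}\label{fG}
f_G=1-\phi-\delta^2\eta^2-Q+ww'\,(UV+\varepsilon-b^2).
\end{equation}

Finally, let $\mathcal D$ be the set of the $10N$ edges of type (b)
\[
e_{k,j}=\{t_{k-1},v_j,y_k,y_k'\}\qquad(1\le k\le N,\quad n-9\le j\le n).
\]
The graphs of Theorem \ref{four} will be of the form $G-D$ with $D\subset\mathcal D$.

\begin{proposition}\label{low}
For every $n\ge14$ there is $\kappa_n>0$ such that $\Lambda(G_{n,N})\ge1+\kappa_n$ for all $N$.
\end{proposition}

\begin{proof}
For a number $\delta>0$ put $\sigma=2^{3-n}\delta$ and
\begin{gather*}
c_0=c_0'=p_0=\sigma/2,\qquad p_1=\delta-\sigma/2,\qquad p_2=\delta-\sigma,\qquad q_3=\sigma,\\
q_j=2^{j-4}\sigma\ \ (j\ge4),\qquad p_j=\delta-2^{j-3}\sigma\ \ (j\ge3),\qquad Y=c_j=c_j'=\delta\ \ (j\ge1).
\end{gather*}
Then $X=C\delta$, where $C>2$ depends only on $n$. Take $\delta=1/(C-1)$ and $z=1-\delta$, so that $b=1$ and $\delta$ has its previous meaning. With $s=\varepsilon/3$, put $w=w'=s$ and
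\[
u_j=v_j=(1-s)2^{-j}\quad(j\le n),\qquad u_{n+1}=v_{n+1}=(1-s)2^{-n}.
\]
Then $a=1$ and $\eta=0$. Let $t_k=T_k=T_{k-1}/2$ and $y_k=y_k'=Y_k=Y_{k-1}/3$. By (\ref{free}), we can arrange that $O_0=\delta$, $O_0'=0$, and for $k\ge1$
\[
O_k=\delta-y_k,\qquad O_k'\cap u_1=0,\qquad O_k'\cap v_1=t_k .
\]
Now $F(u,v)=\delta$ for all $(u,v)\ne(w,w')$, and $\ell(x)=0$ for all $x$. Thus $Q=0$, and (\ref{fG}) gives
\[
f_G=1+s^2\big((1-s)^2+\varepsilon-1\big)\ge1+s^2(\varepsilon-2s)=1+\varepsilon^3/27 .
\]
Here $\varepsilon=\sigma^2/4$ depends only on $n$.
\end{proof}

\section{\label{lem}Two lemmas about weightings with value greater than $1$}

The first lemma shows that a weighting with $f_G>1$ must resemble the one just constructed, as far as the weights of the cells are concerned. All implied constants in this paper are absolute; in particular, they do not depend on $N$.

\begin{lemma}\label{frame}
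Let $n\ge14$. Every weighting of $G=G_{n,N}$ with $f_G>1$ satisfies:
\begin{itemize}
\item[(i)] $0<\sigma\le12\,\delta\,2^{-n}$, $\ \delta<0.23$, and $f_G-1\le\sigma^6/768$;
\item[(ii)] $z\ge3/4$, $\ |\eta|<0.002$, and $0.94<U<1.05$;
\item[(iii)] for $1\le j\le n$, each of $u_j,v_j$ is at least $2^{-j-1}$ and equals $2^{-j}U+O(4^{-n})$;
\item[(iv)] $0.9\,\delta\le Y\le1.05\,\delta$ and $p_0+p_1+p_2\ge\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\rho=\sqrt{ww'}$, $\mu=\sqrt{UV}$ and $s=(w+w')/2$. Since $U+V+2s=2a$, we have $\rho\le s\le a-\mu$. By (\ref{fG}),
\begin{equation}\label{start}
Q<Q+f_G-1\le\rho^2(\mu^2+\varepsilon-b^2)-\phi .
\end{equation}

\medskip\noindent\textbf{Claim A.} \emph{We have $-0.03<\xi<0.042$, $\ s<0.223$, $\ UV>0.67$, $\ \min(U,V)>0.39$, and $2s<0.62\min(U,V)$.}\medskip

Let $d=\max(0,\sigma-b)$. For $j\ge1$, both $c_j$ and $c_j'$ are at most $X-\sigma=\delta-(\sigma-b)$. Hence the terms of $Q$ containing $w$ or $w'$ give $Q\ge(wV+w'U)d^2\ge2\rho\mu d^2$. As $\varepsilon\le\sigma^2/4\le b^2$, we get
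\begin{equation}\label{A1}
\phi+2\rho\mu d^2<\rho^2(\mu^2+\varepsilon-b^2)\le\rho^2\mu^2\le a^4/16 .
\end{equation}
In particular, $\rho\mu>0$ and $d^2<\rho\mu/2$. By the Cauchy--Schwarz inequality, for every $K\ge1$,
\begin{equation}\label{A2}
\varepsilon\le\frac{(b+d)^2}4\le\frac K{4K-1}\,b^2+Kd^2 .
\end{equation}

By (\ref{A1}), the function $g(\xi)=(1-\xi^2)^2+(1+\xi)^4/16$ exceeds $1$ at our value of $\xi$. Since $g'(\xi)=(1+\xi)(17\xi^2-14\xi+1)/4$, this function first decreases and then increases on $[1/3,1]$. Also $g(1/3)=80/81$ and $g(1)=1$. Therefore $\xi<1/3$, and so $\phi\ge\frac{17}9\xi^2$ if $\xi\ge0$.

Next we show that $\rho\le2\mu$. Otherwise $\mu\le a/3$ and $\rho\mu\le2a^2/9$, so $d^2<a^2/9$. Then (\ref{A1}), and (\ref{A2}) with $K=1$, give
\[
0<\mu^2+\varepsilon-b^2\le\tfrac29a^2-\tfrac23b^2 .
\]
Thus $4\xi=a^2-b^2>2a^2/3$, and $\phi>\frac{17}{324}a^4>\rho^2\mu^2$, contradicting (\ref{A1}).

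Suppose that $K\ge1$ and $K\rho\le2\mu$, and let $\vartheta=\sqrt{(3K-1)/(4K-1)}$. Then (\ref{A1}) and (\ref{A2}) give $\phi<\rho^2(\mu^2-\vartheta^2b^2)$. Using $\rho+(\mu-\vartheta b)\le a-\vartheta b$ and $\mu+\vartheta b\le2$, we obtain
\begin{equation}\label{A3}
\mu>\vartheta b,\qquad s<a-\vartheta b,\qquad\phi<\tfrac8{27}(a-\vartheta b)^3 .
\end{equation}
If $\xi>0$, the last inequality implies $(a-\vartheta b)^3/\xi^2>51/8$. We apply this twice.

First take $K=1$. For $\xi>0$ we have $a-\vartheta b\le0.184+1.82\,\xi$. The function $(0.184+1.82\,\xi)^3/\xi^2$ is convex for $\xi>0$, and it is less than $51/8$ at $0.07$ and at $1/3$. Hence $\xi<0.07$. Now (\ref{A3}) gives $\mu>0.75$ and $\rho<0.32$, so we may take $K=4$.

For $K=4$ we have $\vartheta^2=11/15$, and $a-\vartheta b\le0.144+1.86\,\xi$ for $\xi\ge0$. The same argument, with the points $0.042$ and $1/3$, gives $\xi<0.042$. If $\xi\le0$, then $\xi^2\le\phi<\frac8{27}\cdot0.144^3$, so $\xi>-0.03$. By (\ref{A3}), $s<0.223$ and $UV>\frac{11}{15}b^2>0.67$. Since $U+V<2.084$, both $U$ and $V$ exceed $0.39$. Finally, $U(V+2s)\le a^2$ gives
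\[
1+\frac{2s}V<\frac{15a^2}{11b^2}<1.62,
\]
and likewise for $U$. Claim A is proved.

\medskip\noindent\textbf{Claim B.} \emph{We have $0<\sigma<1/4$, $\ \delta-p_2\ge\frac78\sigma$, $\ \delta<0.23$, and $z\ge3/4$.}\medskip

Note that $\mu^2-b^2\le(a-s)^2-b^2=(2-s)(2\xi-s)$ and $\phi\ge1.99\,\xi^2$. With $\zeta=s(2-s)$,
\[
2\rho^2(2-s)\xi-1.99\,\xi^2\le\rho^4(2-s)^2/1.99\le\rho^2\zeta^2/1.99 .
\]
Since $s<0.223$, we have $\zeta-\zeta^2/1.99\ge\frac43s$. So (\ref{start}) yields
\begin{equation}\label{B1}
Q<Q+f_G-1\le ww'\big(\varepsilon-\tfrac43s\big)\le\varepsilon^3/12\le\sigma^6/768 .
\end{equation}
In particular, $0<s<\frac34\varepsilon$. Put
\[
Q_1=\sum_{j\ge1}v_j(c_j-\delta)^2,\qquad Q_2=\sum_{j\ge1}u_j(c_j'-\delta)^2 .
\]
Then $wQ_1+w'Q_2\le Q$, so
\[
\big(\sqrt{Q_1}+\sqrt{Q_2}\big)^2\le\Big(\frac1w+\frac1{w'}\Big)Q\le2s\big(\varepsilon-\tfrac43s\big)\le\tfrac38\varepsilon^2,
\]
and therefore
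\begin{equation}\label{B2}
\sqrt{Q_1}+\sqrt{Q_2}\le0.62\,\varepsilon .
\end{equation}

By averaging, there are $i,j\ge1$ with
\[
|c_i-\delta|+|c_j'-\delta|\le\sqrt{Q_1/V}+\sqrt{Q_2/U}\le\varepsilon .
\]
Hence $X-\sigma\ge2\delta-\varepsilon$. Being nonnegative, $X-\sigma$ is also at least $\delta-\varepsilon/2$. Since $X=z+2\delta=b+\delta$, we get
\[
z\ge\sigma-\varepsilon,\qquad\sigma\le b+\varepsilon/2\le1.03+\sigma^2/8 .
\]
As $\sigma\le2b<2.06$, it follows that $\sigma<1.22$. Thus $\varepsilon<0.38$ and $z\ge\frac23\sigma$.

Let $L=|\ell(c_0)|+|\ell(c_0')|$. Then $L^2\le(1/c_0+1/c_0')Q/z\le3Q/(2\varepsilon)$, and (\ref{B1}) gives
\begin{equation}\label{B3}
L^2\le\tfrac32ww',\qquad L^2\le\varepsilon^2/8 .
\end{equation}
By definition, for $1\le j\le n$,
\begin{equation}\label{ell}
\ell(c_{j-1})=\eta-u_j+V_j,\qquad\ell(c_{j-1}')=\eta-U_j+V_j .
\end{equation}
Taking $j=1$ and using $2\eta=U+w-V-w'$, we obtain
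\begin{equation}\label{B4}
|u_1-U_1|\le L,\qquad|v_1-V_1|\le|w-w'|+L .
\end{equation}
By (\ref{B3}), the Cauchy--Schwarz inequality and Claim A,
\[
|w-w'|+L\le\sqrt{11/8}\,(w+w')<0.73\min(U,V).
\]
Consequently,
\begin{equation}\label{B5}
\frac1{u_1}+\frac1{U_1}\le\frac{8.6}U,\qquad\frac1{v_1}+\frac1{V_1}\le\frac{8.6}V .
\end{equation}

Now set
\[
d_1=c_0'+p_1-\delta,\qquad d_2=c_0+p_0+p_2-\delta,\qquad d_3=p_0+p_1-\delta .
\]
We have $u_1v_1d_1^2+u_1V_1d_2^2+U_1v_1d_3^2\le Q$, so by (\ref{B5}) and (\ref{B1}),
\begin{equation}\label{B6}
|d_1|+|d_2|+|d_3|\le\Big(\frac{8.6^2}{0.67}\cdot\frac{\varepsilon^3}{12}\Big)^{1/2}\le2\varepsilon .
\end{equation}
Choose $i\ge2$ minimizing $|c_i-\delta|$ and $j\ge2$ minimizing $|c_j'-\delta|$. By (\ref{B5}) and (\ref{B2}),
\[
|c_1-\delta|+|c_i-\delta|+|c_1'-\delta|+|c_j'-\delta|\le\sqrt{8.6/0.39}\,\big(\sqrt{Q_1}+\sqrt{Q_2}\big)\le3\varepsilon .
\]
These four vertices are disjoint from $c_0,c_0',p_0,p_1,p_2$, which weigh $2\delta+d_1+d_2$ in total. Since $X=b+\delta$, we get the first of the two relations
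\begin{equation}\label{B7}
5\delta\le b-d_1-d_2+3\varepsilon,\qquad\sigma+p_2=\delta+d_1+d_2-d_3 ;
\end{equation}
the second is an identity. Together with (\ref{B6}) they give
\[
\sigma\le\tfrac15b+\tfrac45(d_1+d_2)-d_3+\tfrac35\varepsilon\le0.206+0.65\,\sigma^2 .
\]
This inequality fails at $\sigma=1/4$ and at $\sigma=1.22$, and by convexity it fails in between. Hence $\sigma<1/4$ and $\varepsilon\le\sigma/16<1/64$. Now (\ref{B6}) and (\ref{B7}) give
\[
\delta-p_2\ge\sigma-2\varepsilon\ge\tfrac78\sigma,\qquad\delta\le\tfrac15b+\varepsilon<0.23,\qquad z=b-\delta\ge\tfrac45b-\varepsilon>\tfrac34 .
\]
Claim B is proved.\medskip

Put $\tau=\sigma^{5/2}/16$, so that $\tau<0.002$. If some vertices of $X$ with a common set $S(x)$ have total weight at least $\sigma/2$, then $|\ell(x)|\le\tau$ for these vertices, by (\ref{B1}) and $z\ge3/4$. This applies to $p_0\cup p_1$, whose weight is at least $\delta-2\varepsilon\ge\frac34\sigma$. Hence $|\eta|\le\tau$. Also $w+w'<\frac32\varepsilon<0.024$ and $L<0.006$. Since $U=a+\eta-w$ and $V=a-\eta-w'$, both $U$ and $V$ lie in $(0.94,1.05)$, which proves (ii). By (\ref{B4}),
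\begin{equation}\label{base}
u_1,U_1>0.46,\qquad v_1>0.45 .
\end{equation}

\medskip\noindent\textbf{Claim C.} \emph{Let $1\le j\le n$, and suppose that $u_i,v_i\ge2^{-i-1}$ for $1\le i\le j$. Then $\sigma\le12\,\delta\,2^{-j}$. If $j<n$, then also $u_{j+1},v_{j+1}\ge2^{-j-2}$.}\medskip

For $j\le3$ the first assertion follows from $\delta\ge\frac78\sigma$. Let $j\ge4$ and $3\le i\le j$. Both $u_iv_2$ and $u_2v_i$ are at least $2^{-i-4}$. So by (\ref{B1}) and $\sigma<1/4$,
\[
|p_{i-1}+q_i-\delta|\le\beta_i,\qquad|p_i+R_i-\delta|\le\beta_i,\qquad\text{where }\ \beta_i=2^{i/2}\sigma/100 .
\]
Hence $R_3\ge\delta-p_2-\beta_3\ge\frac78\sigma-\beta_3$. For $i\ge4$ we get $q_i\ge R_{i-1}-2\beta_i$, that is, $R_i\ge2R_{i-1}-2\beta_i$. Also $\delta\ge R_j-\beta_j$. Therefore
\begin{align*}
2^{3-j}\delta&\ge\tfrac78\sigma-\beta_3-\sum_{i=4}^j2^{4-i}\beta_i-2^{3-j}\beta_j\\
&\ge(0.875-0.03-0.14-0.02)\,\sigma>\tfrac23\sigma,
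\end{align*}
which proves the first assertion.

Let $j<n$. Since $\sigma<1/4$ and $\sigma<3\cdot2^{-j}$, we have $\sigma^22^{j+1}<3/2$ and $\tau<0.024\cdot2^{-j}$. For $1\le i\le j$, inequality (\ref{B2}) gives
\[
|c_i-\delta|\le\sqrt{Q_1/v_i}\le0.155\,\sigma^22^{(j+1)/2}<0.2\,\sigma,
\]
and likewise for $c_i'$. So $c_i,c_i'\ge\sigma/2$, and hence $|\ell(c_i)|,|\ell(c_i')|\le\tau$. By (\ref{ell}),
\[
|u_{i+1}-U_{i+1}|\le2\tau,\qquad|V_{i+1}-U_{i+1}|\le2\tau\qquad(1\le i\le j),
\]
and $|V_1-U_1|\le\tau+L$. Thus $u_{i+1}$ and $U_{i+1}$ are within $\tau$ of $U_i/2$, and by induction they are within $2\tau$ of $2^{-i}U_1$. Moreover,
\[
v_{j+1}-u_{j+1}=(V_j-U_j)-(V_{j+1}-U_{j+1}).
\]
It follows that
\begin{equation}\label{C1}
|u_{j+1}-2^{-j}U_1|,\ |v_{j+1}-2^{-j}U_1|\le
\begin{cases}6\tau+L&\text{if }j=1,\\ 6\tau&\text{if }j\ge2.\end{cases}
\end{equation}
Together with (\ref{base}), $\tau<0.024\cdot2^{-j}$ and $L<0.006$, this proves Claim C.\medskip

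By (\ref{base}) and induction, the hypothesis of Claim C holds for $j=n$. This proves (i) and the lower bounds in (iii). Now $\sigma=O(2^{-n})$, so $\tau,L,\eta,w,w'$ are all $O(4^{-n})$, and the rest of (iii) follows from (\ref{B4}) and (\ref{C1}). Finally, $u_2v_2(Y-\delta)^2\le Q$ gives $|Y-\delta|\le0.3\,\sigma^3\le0.05\,\delta$, and
\[
p_0+p_1+p_2=2\delta+d_1+d_2-\sigma\ge2\delta-\tfrac98\sigma\ge\delta .
\]
This proves (iv).
\end{proof}

The second lemma describes the weights inside the cells $u_3$ and $Y$. Most of these weights are too small to be controlled by the inequality $f_G>1$, so here we use optimality. The reason it works is that an irregular splitting costs more, through $Q$, than all the deleted edges from that level on.

\begin{lemma}\label{tail}
There is $n_0$ such that the following holds for all $n\ge n_0$, $N\ge1$ and $D\subset\mathcal D$. If a weighting satisfies $f_{G-D}=\Lambda(G-D)>1$, then for $1\le k\le N$,
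\begin{itemize}
\item[$(A_k)$] each of $y_k,y_k',Y_k$ lies between $0.3\,Y_{k-1}$ and $0.4\,Y_{k-1}$;
\item[$(B_k)$] each of $t_k,T_k$ lies between $0.4\,T_{k-1}$ and $0.6\,T_{k-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $f_G\ge f_{G-D}>1$, Lemma \ref{frame} applies. Associate with $A_k$ the terms of $Q$ given by the pairs $(t_{k-1},v)$, $v\in V_2$. Associate with $B_k$ the terms given by the vertices $y_k$ and $y_k'$.

Suppose that some statement in the list $A_1,B_1,A_2,B_2,\dots$ fails, and let $k$ be the index of the first one that does. Write $J=T_{k-1}Y_{k-1}^2$. We have $T_0\ge1/16$, $0<Y_0<1/4$ and $t_0/T_0=1/2+O(4^{-n})$. So, for large $n$, the earlier statements imply
\begin{equation}\label{T1}
J>0,\qquad Y_{k-1}\le4\,T_{k-1},\qquad0.4\,T_{k-1}\le t_{k-1}\le1.5\,T_{k-1}.
\end{equation}

If the first false statement is $A_k$, then two of the numbers $y_k,y_k',Y_k$ differ by at least $Y_{k-1}/30$. So one of the numbers $F(t_{k-1},v_j)-\delta$, $j=3,4,5$, has absolute value at least $Y_{k-1}/60$. The terms associated with $A_k$ then sum to at least
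\[
t_{k-1}\,2^{-6}\,(Y_{k-1}/60)^2 .
\]
If the first false statement is $B_k$, then $|\ell(y_k')-\ell(y_k)|=|t_k-T_k|\ge0.2\,T_{k-1}$. Since $A_k$ holds, the terms associated with $B_k$ sum to at least
\[
\tfrac34\cdot0.3\,Y_{k-1}\,(0.1\,T_{k-1})^2 .
\]
By (\ref{T1}), in both cases the sum is at least $10^{-6}J$.

We now change the weighting, keeping the total weight of every cell. Go through the first false statement and all later ones in order. For $A_i$, redistribute the weight of $Y_{i-1}$ so that $y_i=y_i'=Y_i$. For $B_i$, redistribute the weight of $T_{i-1}$ so that $t_i=T_i$. Then use (\ref{free}) to arrange, for these statements $A_i$ and $B_i$ respectively, that
\[
O_i=\delta-y_i,\qquad(O_i'\cap u_1)-(O_i'\cap v_1)=\eta-t_i .
\]
Arrange also that $O_0=\delta$ and $(O_0'\cap u_1)-(O_0'\cap v_1)=\eta$. For all remaining sets $O_i$ and $O_i'$, keep their weight in each cell. This is possible, because
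\[
0\le\delta-y_i\le\delta\le p_0+p_1+p_2\qquad\text{and}\qquad|\eta|+t_i<1/4\le\min(u_1,v_1).
\]

After the change, the terms associated with the first false statement and with all later ones vanish. So do the term of $y_{N+1}$ and the terms with $F(u,v)=O_0$. The terms associated with earlier statements are unchanged. The sum of the other terms of $Q$, and everything else in (\ref{fG}), depends only on $w,w',z$ and the total weights of the cells. Hence $f_G$ increases by at least $10^{-6}J$.

The edges $e_{i,j}$ with $i<k$ keep their weights. By Lemma \ref{frame}(iii) and (\ref{T1}), the new total weight of those with $i\ge k$ is at most
\[
(v_{n-9}+\dots+v_n)(t_{k-1}+T_{k-1})Y_{k-1}^2=O(2^{-n})\,J .
\]
So for large $n$ the value of $f_{G-D}$ increases, a contradiction.
\end{proof}

\section{\label{pf}Proofs}

\begin{proof}[\textbf{Proof of Theorem \ref{four}}]
Fix a sufficiently large $n$, independent of $N$, and let $\kappa=\kappa_n$ be as in Proposition \ref{low}. Let $G=G_{n,N}$.

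First we show that $\Lambda(G-\mathcal D)=1$. Otherwise both lemmas apply to an optimal weighting of $G-\mathcal D$. The edge $e_{1,n}$ then has weight
\[
u_4v_ny_1y_1'\ge2^{-n-6}(0.27\,\delta)^2,
\]
while $f_G-1\le(12\,\delta\,2^{-n})^6/768$, which is smaller. So $f_{G-\mathcal D}<1$, a contradiction.

Order $\mathcal D$ lexicographically by $(k,j)$. We claim that for any weighting as in Lemma \ref{tail},
\begin{equation}\label{thick}
\parbox{0.85\textwidth}{the weight of each edge of $\mathcal D$ is at most $0.4^N$ plus the total weight of the later edges of $\mathcal D$.}
\end{equation}
Indeed, $e_{k,j}$ weighs $W_kv_j$, where $W_k=t_{k-1}y_ky_k'$. If $k=N$, this is at most $y_N\le0.4^N$. Let $k<N$. By Lemma \ref{tail} and $t_{k-1}\le1.5\,T_{k-1}$,
\[
\frac{W_{k+1}}{W_k}\ge\frac{0.4}{1.5}\Big(\frac{0.3^2}{0.4}\Big)^2>\frac1{80}.
\]
By Lemma \ref{frame}(iii), for large $n$ we have $v_{n-9}\ge160\,v_n$, and $v_j\le\sum_{j<i\le n}v_i+2v_n$ for $n-9\le j\le n$. Hence
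\[
W_kv_j\le\sum_{j<i\le n}W_kv_i+W_{k+1}v_{n-9},
\]
which proves (\ref{thick}).

Let $M=10N$. For $0\le m<2^M$, write $m$ with $M$ binary digits, the most significant first. Let $D_m$ contain the $i$th edge of $\mathcal D$ exactly when the $i$th digit is $1$, and put $\Lambda_m=\Lambda(G-D_m)$. Thus
\[
\Lambda_0\ge1+\kappa,\qquad\Lambda_{2^M-1}=1 .
\]
To pass from $G-D_m$ to $G-D_{m+1}$, we delete one edge of $\mathcal D$ and restore all later ones, none of which belongs to $G-D_m$. If $\Lambda_m>1$, we apply (\ref{thick}) to an optimal weighting of $G-D_m$ and obtain
\[
\Lambda_{m+1}\ge\Lambda_m-0.4^N .
\]
Given $\gamma\in[1,1+\kappa]$, take the least $m$ with $\Lambda_m\le\gamma$. If $m=0$, then $\Lambda_0=\gamma$. Otherwise $\Lambda_{m-1}>\gamma\ge1$, and so $\Lambda_m>\gamma-0.4^N$. In both cases $G-D_m$ is the required graph.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main} and Corollary \ref{prod}}]
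We use the product from \cite{Peng} and \cite{GiSh}. For an $i$-graph $G_1$ and a $j$-graph $G_2$ on disjoint vertex sets, let $G_1*G_2$ have the edges $e_1\cup e_2$, where $e_1\in E(G_1)$ and $e_2\in E(G_2)$. Then
\[
\Lambda(G_1*G_2)=\Lambda(G_1)\Lambda(G_2)\max_{0\le t\le i+j}\Big(\frac ti\Big)^i\Big(\frac{i+j-t}j\Big)^j=\Lambda(G_1)\Lambda(G_2).
\]
Take the graphs of Theorem \ref{four}, and for Corollary \ref{prod} multiply them by $H$. If necessary, multiply further by a single edge to reach uniformity $r$. We see that in both statements $\theta$ is the supremum of $\lambda^{(1)}(G)$ over the monotone property
\[
\mathcal P_\theta=\{G:\ G\text{ is an $r$-graph and }\lambda^{(1)}(G)\le\theta\}.
\]
Blowing up the vertices of $G$ does not change $\lambda^{(1)}(G)$. If the sizes of the classes are asymptotically proportional to an optimal weighting, then the edge densities of the blow-ups tend to $\lambda^{(1)}(G)$. Hence $\pi(\mathcal P_\theta)\ge\theta$. On the other hand, $\pi(\mathcal P_\theta)\le\lambda^{(1)}(\mathcal P_\theta)\le\theta$. So $\mathcal P_\theta$ is flat with density $\theta$, and $\lambda^{(\alpha)}(\mathcal P_\theta)=\theta$ for $\alpha>1$ by Nikiforov's theorem.
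\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{jump}}]
Let $\theta$ lie in the given interval and let $c>0$. Choose $\theta_1\in(\theta,\theta+c)$ in the same interval. The property $\mathcal P_{\theta_1}$ contains arbitrarily large graphs of edge density at least $(\theta+\theta_1)/2$. Their subgraphs of order $m$ also belong to $\mathcal P_{\theta_1}$, and so have at most $\theta_1m^r/r!$ edges. For large $m$ this is less than $(\theta+c)\binom mr$. Thus $\theta$ is not a jump.
\end{proof}

\section{\label{rem}Concluding remarks}

Pikhurko \cite{Pik} proved that the Lagrangian of every $r$-graph is the Tur\'an density of a finite forbidden family. So, for $r\ge4$, the Tur\'an densities of finite families are dense in the interval of Theorem \ref{main}.

We have not settled the conjecture of Erd\H os for $r=3$. In Proposition \ref{iden}, two pairs of parts constrain the weights of each other, and this needs four vertices in an edge.\medskip

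\noindent\textbf{Problem 1.} \emph{Is $2/9$ a jump for $3$-graphs?}\medskip

Our constant $\kappa$ is effective but very small, because the method controls the weights only while the gain over a single edge is small. It therefore says nothing about the following question, whose analogue for $3$-graphs has a negative answer by \cite{BaTa}.\medskip

\noindent\textbf{Problem 2.} \emph{Is every number in $[3/32,1]$ a Tur\'an density of $4$-graphs?}

\end{document}
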